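\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[An effective Efimov theorem]{An effective Efimov theorem: exponential bending of negatively curved discs in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an effective form of Efimov's Theorem. Suppose that a $C^2$ surface immersed in $\R^3$ has Gaussian curvature $K\le -1$ and contains a compact intrinsic ball of large radius $R$. Then within distance $3$ of the center there is a point where the mean curvature is at least $\sinh(cR)$ in absolute value. Here $c>0$ is an absolute constant. No lower bound for $K$ and no control of its derivatives are assumed. Exponential growth is the correct order, even for discs of the hyperbolic plane.
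\end{abstract}

\maketitle

Hilbert showed in 1901 (\cite{hi}) that the hyperbolic plane cannot be smoothly and isometrically immersed in $\R^3$. In 1964 Efimov (\cite{ef}) removed the assumption that the curvature is constant. A detailed account of his proof was given by Klotz Milnor (\cite{mi}), and later developments are surveyed in \cite{al}.

\begin{theorem}[Efimov's Theorem]
No complete surface $C^2$ immersed in $\R^3$ has Gaussian curvature bounded above by a negative constant.
\end{theorem}

In 2014 Mendon\c ca (\cite{me}) and, independently, G\'alvez, Mart\'\i nez and Teruel (\cite{gmt}) proved that a complete surface with compact boundary and $K\le-\kappa<0$ has finite total curvature.

These results need a complete surface or a complete end. They say nothing about a disc of finite radius $R$, and hyperbolic discs of every radius can in fact be immersed. This leaves the problem of making Efimov's Theorem effective: \emph{how strongly must a disc of radius $R$ with $K\le -1$ bend?}

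The question arises in the elasticity of thin growing sheets, where it has been studied for $K\equiv-1$ by means of the sine-Gordon equation. Gemmer and Venkataramani (\cite{gv}) obtained a lower bound for the principal curvatures of smooth hyperbolic discs. Shearman and Venkataramani (\cite{sv}) supported an exponential law by a heuristic estimate and by numerical experiments. For variable curvature that equation is not available. The only general estimate known to us is linear in $R$: if both principal curvatures are at least $\ep$ in absolute value on the whole disc, then lifting great circles through the Gauss map gives $R\le\pi/\ep$.

We prove that the exponential law holds for all surfaces with $K\le -1$, and that it already holds near the center of the disc.

\begin{theoremA}
There are absolute constants $c>0$ and $R_0$ with the following property. Let $\varphi:M\to\R^3$ be a $C^2$ immersion of a surface without boundary, with $K\le-1$. Assume that the closed intrinsic ball with center $p$ and radius $R\ge R_0$ is compact. Then there is a point $q$, at distance at most $3$ from $p$, where the principal curvatures satisfy
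$$\min\{|k_1(q)|,|k_2(q)|\}\le e^{-cR}.$$
In particular the mean curvature satisfies $|H(q)|\ge\sinh(cR)$.
\end{theoremA}

Theorem A contains Efimov's Theorem. On a complete surface one may let $R\to\infty$, and a principal curvature would then vanish somewhere in a fixed compact ball.

Let $\mathcal E(R)$ be the infimum of $\sup|H|$ over all compact balls of radius $R$ in $C^2$ immersed surfaces with $K\le-1$. Let $\mathcal E_{\rm hyp}(R)$ be the same infimum, taken only over discs of the hyperbolic plane.

\begin{corollaryB}
For $R\ge R_0$ we have $\sinh(cR)\le\mathcal E(R)\le\mathcal E_{\rm hyp}(R)\le\cosh R$. Thus $\log\mathcal E(R)$ and $\log\mathcal E_{\rm hyp}(R)$ both have exact order $R$.
\end{corollaryB}

\begin{remark}
Corollary B shows that $c\le1$. Our constant is very small, and we do not determine the best one.
\end{remark}

\begin{remark}
Theorem A imposes no condition at the boundary. On a complete surface with $K\le -1$ and arbitrary boundary, compact or not, it forces $|H|$ to be exponentially large near each point far from the boundary. This applies in particular to the ends studied in \cite{me} and \cite{gmt}.
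\end{remark}

\begin{remark}
The strategy is that of \cite{ef} and \cite{mi}, in the localized form given in \cite{me}. One pulls back the round metric by the Gauss map, lifts regions of the sphere by advancing concave fronts far from the boundary, excludes lifted half great circles, and compares areas with $4\pi$. Lemma \ref{planar} is a quantitative version of Efimov's main lemma, and the curves in Claim \ref{chains} are a variant of his chains. Lemma \ref{halfcircle} is the counterpart of the lemma on geodesics of length $\pi$ in \cite{me}. Lemma \ref{shortest} is in the spirit of the fact that shortest paths in polygons are shortest for all norms at once (\cite{hs}), and the averaging of vertices goes back to Birkhoff's curve shortening. The new points are the uniform cost in Lemma \ref{median} and the weight which is halved in Lemma \ref{halving}.
\end{remark}

\section{\bf Notations}

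Let $\varphi:M\to\R^3$ be a smooth immersion of an oriented surface with $K<0$. Its Gauss map $N:M\to S^2$ is a local diffeomorphism. We write $\alpha$ for the induced metric and $\beta$ for the pullback of the round metric by $N$. Distances in $M$ refer to $\alpha$ unless we say otherwise. We write $\Var$ for total variation and $\conv$ for convex hull.

A \emph{lift} of a set $Z\subset\R^3-\{0\}$ is a continuous map $s:Z\to M$ with $N(s(x))=x/|x|$. Lifts of curves are defined in the same way. We use three standard properties of local homeomorphisms:
\begin{enumerate}
\item a lift of a curve, or of a connected set, is determined by one of its values;
\item if all curves of a continuous family have lifts, and the initial points of these lifts vary continuously, then the lifts vary continuously;
\item a lift of a compact set extends to a neighborhood of that set.
\end{enumerate}
A lift of a convex set is constant on radial segments. It is therefore the same thing as a lift of the radial projection of the set to $S^2$.

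The \emph{polygon} $(x_0,\dots,x_n)$ is the broken line with these vertices, assumed to miss the origin. Multiplying a vertex by a positive number only reparametrizes the radial projection, so it does not affect lifting. For $0<\de<1$, a subset of $\R^3$ is \emph{$\de$-bounded} if there is a unit vector $e$ such that $\ip xe\ge\de$ and $|x|\le1/\de$ for all its points $x$.

\section{\bf An idea of the proof of Theorem A}\label{idea}

We begin with two reductions. On a neighborhood of the compact ball, approximate $\varphi$ in the $C^2$ topology by smooth immersions, and rescale these by factors tending to $1$ so that $K\le-1$. Their closed balls of radius $R-1$ are eventually compact, and the conclusion of Theorem A passes to the limit. After adjusting $c$ and $R_0$, we may thus assume that $\varphi$ is smooth.

Since $K<0$, the map $\exp_p$ is a local diffeomorphism on the open disc of radius $R$ in $T_pM$. We replace $M$ by this disc and $\varphi$ by $\varphi\circ\exp_p$. From now on $M$ is an oriented open disc, and
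$$M_r=\{x\in M\mid d_\alpha(p,x)\le r\}$$
is compact for every $r<R$. By area comparison, the $\beta$-area of $M_2$ is
\begin{equation}\label{area}
\int_{M_2}|K|\,dA_\alpha\ge2\pi(\cosh2-1)>4\pi .
\end{equation}

Suppose that $|k_1|,|k_2|\ge\ep$ on $M_3$. By (\ref{area}) there are two distinct points $a,b$ with the same normal. We join them by a lifted spherical polygon, and we surround its vertices by lifted discs, of radii $w_i$ comparable to $\ep$. The weight $\sum1/w_i$ is at most a multiple of $\ep^{-3}$.

The absence of concave points, in quantitative form, lets us replace consecutive vertices by their sum while moving only a bounded distance in $M$. If a long stretch of the polygon stays well inside a hemisphere, this reduces the number of vertices. If a stretch nearly leaves every hemisphere, then a suitable sum is a short vector, and the disc around it becomes much larger after projection to $S^2$. In both cases the weight decreases. So the weight can be halved at bounded cost. As it is bounded below, $R$ is at most a multiple of $1+\log(1/\ep)$.

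\section{\bf Some basic facts}

Let $y$ be a local diffeomorphism from a planar domain to $\R^2$. The \emph{$y$-length} of a curve $\gamma$ is the Euclidean length of $y\circ\gamma$. The next lemma is proved in the Appendix.

\begin{lemma}\label{shortest}
Let $Q\subset\R^2$ be a compact disc with piecewise smooth boundary and nonzero angles, and let $y$ be a smooth local diffeomorphism from a neighborhood of $Q$ to $\R^2$. Let $\sigma,\gamma$ be rectifiable curves in $Q$ with the same endpoints, where $\sigma$ has least $y$-length among such curves. Then every linear function $l$ on $\R^2$ satisfies
$$\Var(l\circ y\circ\sigma)\le\Var(l\circ y\circ\gamma).$$
\end{lemma}

Set $\psi(x)=x_2+(x_1^2-1)/6$, and for $0\le t\le5/6$ set
$$E=\{|x_1|\le1,\ x_2=1-|x_1|\},\qquad D_t=\{|x_1|\le1,\ x_2\le1-|x_1|,\ \psi\ge t\}.$$
The arc $E$ consists of two sides of the triangle with vertices $(-1,0)$, $(0,1)$, $(1,0)$. The set $D_t$ is the part of this triangle above a concave parabola. As $t$ decreases, $D_t$ grows from the point $(0,1)$ to a disc $D_0$ containing $E$.

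\begin{lemma}\label{planar}
Let $0\le t<5/6$, and let $u$ be a smooth function near $D_t$ with $-1\le\det D^2u<0$ on $D_t$. Put $y=\nabla u$. Then each point of $D_t$ with $\psi>t$ can be joined to $E$ by a curve in $D_t$ of $y$-length at most $240$.
\end{lemma}

\begin{proof}
Fix $P=(P_1,P_2)\in D_t-E$ with $h=\psi(P)-t>0$. Note that $h<1$. In the coordinates $x_1'=x_1-P_1$ and $x_2'=x_2-P_2+P_1x_1'/3$ we have
$$\psi-\psi(P)=x_2'+(x_1')^2/6 .$$
Consider
$$Q=\{x\in D_t\mid\psi(x)\le t+2h,\ |x_1'|\le5\sqrt h\}.$$
This is the region between two graphs over an interval, and $P$ is an interior point of it. Its boundary consists of a bottom arc in $\{\psi=t\}$, at most two vertical sides, and a top arc $S$. Each point of $S$ lies in $E$ or in $\{\psi=t+2h\}$. Since $|\det D^2u|\le1$, the area of $Q$ in the metric induced by $y$ is at most $20h^{3/2}$.

Put $m_\pm=P_1/3\pm\sqrt h/2$ and $l_\pm(y)=y_1-m_\pm y_2$. For every vector $Y\in\R^2$ we have
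\begin{equation}\label{norms}
|l_\pm(Y)|\le2|Y|,\qquad |Y|\le\frac2{\sqrt h}\bigl(|l_+(Y)|+|l_-(Y)|\bigr).
\end{equation}

\begin{claim}\label{chains}
There are curves $\gamma_\pm$ in $Q$ from $P$ to $S$ with $\Var(l_\pm\circ y\circ\gamma_\pm)\le8h$.
\end{claim}

Fix the sign and drop it from $m_\pm$ and $l_\pm$. Let $g=x_2'\pm\frac12\sqrt h\,x_1'$, $T=(1,-m)$ and $e_2=(0,1)$. Each vector $X=e_2+\la T$ satisfies
$$dg(X)=1,\qquad d(l\circ y)(X)=D^2u(T,e_2)+\la\,D^2u(T,T).$$
At a point where $D^2u(T,T)\ne0$, some $\la$ makes the last expression vanish. At the other points of $Q$ we have $D^2u(T,e_2)^2=-\det D^2u\le1$. Hence a partition of unity gives a smooth vector field $X$ near $Q$ with $dg(X)=1$ and $|d(l\circ y)(X)|<2$.

We have $g(P)=0$ and $g\le4h$ on $Q$. So the integral curve of $X$ from $P$ reaches $\partial Q$ in time at most $4h$, and it stays in $\{g\ge0\}$. On that half-plane
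$$\psi-\psi(P)\ge(x_1')^2/6-\tfrac12\sqrt h\,|x_1'|.$$
The right side is always at least $-3h/8$, and it exceeds $h$ when $|x_1'|=5\sqrt h$. Thus the curve meets neither the bottom nor the vertical sides, and it ends on $S$. Claim \ref{chains} follows.

\begin{claim}\label{step}
The point $P$ can be joined to $S$ by a curve in $Q$ of $y$-length at most $70\sqrt h$.
\end{claim}

Let $f(x)$ be the least $y$-length of a curve in $Q$ from $P$ to $x$, and let $d=\min_Sf>0$. We measure lengths and gradients in the metric induced by $y$. The function $f$ is Lipschitz, with $|\nabla f|\le1$ almost everywhere. By the coarea formula there is $\tau\in(d/2,d)$ such that $f^{-1}(\tau)$ has one-dimensional Hausdorff measure at most $40h^{3/2}/d$.

This level set separates $P$ from the connected set $S$. If a closed subset of a closed disc separates two points, then so does one of its components (\cite{ku}, \S57). Hence a component $\Gamma$ of $f^{-1}(\tau)$ separates $P$ from $S$, and $\gamma_\pm$ meets $\Gamma$ at some point $P_\pm$. A continuum of finite one-dimensional measure is arcwise connected (\cite{fa}, Lemma 3.12). So $P_-$ and $P_+$ are joined in $\Gamma$ by an arc of $y$-length at most $40h^{3/2}/d$.

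Let $\sigma$ be a shortest curve in $Q$ from $P$ to $P_+$. We apply Lemma \ref{shortest} twice. For $l_+$ we compare $\sigma$ with the part of $\gamma_+$ ending at $P_+$. For $l_-$ we compare it with the part of $\gamma_-$ ending at $P_-$, followed by the arc in $\Gamma$. By (\ref{norms}),
$$\frac d2\le\tau\le\frac2{\sqrt h}\Bigl(8h+8h+\frac{80h^{3/2}}d\Bigr)=32\sqrt h+\frac{160h}d .$$
This gives $d\le70\sqrt h$ and proves Claim \ref{step}.

The curve given by Claim \ref{step} ends either on $E$ or at a point where $\psi-t=2h$. In the second case we repeat the construction from that point. Since $\psi-t<1$ on $D_t$, we reach $E$ after finitely many steps. The total $y$-length is at most $70/(1-2^{-1/2})<240$.
\end{proof}

\begin{lemma}\label{convex}
Let $Z,Z'\subset\R^3$ be compact convex sets with $0\notin\conv(Z\cup Z')$, and let $s$ be a lift of $Z$. Assume that for all $x\in Z$ and $x'\in Z'$ the segment from $x$ to $x'$ has a lift in $M_r$ starting at $s(x)$. Then $s$ extends to a lift of $\conv(Z\cup Z')$ in $M_r$.
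\end{lemma}

\begin{proof}
The lifted segments define a continuous map $\tilde s:Z\times Z'\times[0,1]\to M_r$. It is locally constant on each fiber of $(x,x',t)\mapsto(1-t)x+tx'$, because $N$ is locally injective. These fibers are connected: the values of $t$ which occur in a fiber form an interval, and the part of the fiber with $t$ fixed is compact and convex. So $\tilde s$ descends to a continuous map on $\conv(Z\cup Z')$.
\end{proof}

\section{\bf Proof of Theorem A}

We keep the setting of Section \ref{idea}. The constants in this section do not depend on $\varphi$, $r$ or $R$.

\begin{lemma}\label{median}
Let $(v_0,v_1,v_2)$ be a $\de$-bounded polygon with a lift in $M_r$. Put $C=10^3\de^{-4}$ and assume that $r+C<R$. Then the segment from $v_0$ to $(v_1+v_2)/2$ has a lift in $M_{r+C}$. This lift joins the points of the given lift which correspond to $v_0$ and to the midpoint of the second edge.
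\end{lemma}

\begin{proof}
If $v_0,v_1,v_2$ are linearly dependent, the polygon projects onto an arc of an open half great circle. By uniqueness of lifts, the given lift factors through a lift of this arc, and the assertion follows.

Otherwise let $\xi:\R^2\to\R^3$ be the affine map taking $(-1,0)$, $(0,1)$, $(1,0)$ to $v_0,v_1,v_2$. Its partial derivatives $\xi_1,\xi_2$ are constant vectors of norm at most $2/\de$. The number $\Delta=\det(\xi,\xi_1,\xi_2)$ is a nonzero constant, and $\de\le|\xi|\le1/\de$ on $D_0$. We identify $\R^2$ with its image under $\xi$, so that we are given a lift of $E$.

\begin{claim}\label{apriori}
If a lift $s$ of $D_t$ agrees with the given lift on $E\cap D_t$, then $s(D_t)\subset M_{r+C}$.
\end{claim}

We may assume that $t<5/6$. Extend $s$ to a neighborhood of $D_t$, and set
$$\phi=\varphi\circ s,\qquad u=\frac{\de^2}{|\Delta|}\ip\phi\xi,\qquad y=\nabla u .$$
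Since $d\phi$ is orthogonal to $\xi$, we have $y_i=\de^2|\Delta|^{-1}\ip\phi{\xi_i}$. The unit normal $n=\xi/|\xi|$ satisfies
$$K\,\partial_1\phi\times\partial_2\phi=\partial_1n\times\partial_2n=\Delta|\xi|^{-3}n .$$
Therefore, on $D_t$,
$$\det D^2u=\frac{\de^4}{\Delta^2}\ip{\partial_1\phi\times\partial_2\phi}{\xi_1\times\xi_2}=\frac{\de^4}{K|\xi|^4}\in[-1,0).$$
Moreover
$$\Delta\,d\phi=\ip{d\phi}{\xi_1}\,\xi_2\times\xi+\ip{d\phi}{\xi_2}\,\xi\times\xi_1,$$
and hence $|d\phi|\le4\de^{-4}|dy|$. By Lemma \ref{planar} and continuity, each point of $s(D_t)$ is within distance $960\de^{-4}$ of the lift of $E$. This proves Claim \ref{apriori}.

Consider the set of $t\in[0,5/6]$ for which a lift as in Claim \ref{apriori} exists. It is an interval containing $5/6$. It is relatively open, since lifts of compact sets extend to neighborhoods. To see that it is closed, let $t$ be its infimum. The lifts of the sets $D_{t'}$ with $t'>t$ are compatible, and they define a lift of $D_t\cap\{\psi>t\}$. This lift takes values in the compact set $M_{r+C}$, on which $dN$ has bounded inverse. So it is Lipschitz and extends to $D_t$.

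Thus $D_0$ has a lift in $M_{r+C}$ extending that of $E$. On the segment from $(-1,0)$ to $(\frac12,\frac12)$ we have $\psi=(1+x_1)^2/6\ge0$. So this segment lies in $D_0$, and the lemma follows.
\end{proof}

Applying Lemma \ref{median} to $(v_0,v_1,v_2)$ and to $(v_3,v_2,v_1)$ gives the following \emph{merging rule}. If a $\de$-bounded polygon $(v_0,v_1,v_2,v_3)$ has a lift in $M_r$, and $r+10^3\de^{-4}<R$, then $(v_0,v_1+v_2,v_3)$ has a lift in $M_{r+10^3\de^{-4}}$ with the same endpoints.

\begin{lemma}\label{halfcircle}
For each $0<\eta<1$ there is $C=C(\eta)$ with the following property. Suppose that a half great circle has a lift in $M_r$. Suppose also that the closed spherical discs of radius $\eta$ about its endpoints have lifts in $M_r$, which agree with it at these endpoints. Then $R\le r+C$.
\end{lemma}

\begin{proof}
Let $\pm\nu$ be the endpoints and $s_\pm$ the lifts of the discs. Put $\de=\eta/3$ and $C=8\cdot10^3\de^{-4}$, and assume that $r+C<R$. Call a meridian from $\nu$ to $-\nu$ \emph{liftable} if it has a lift from $s_+(\nu)$ to $s_-(-\nu)$.

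Suppose that the meridian through a unit vector $e\perp\nu$ is liftable. Let $e'$ be a unit vector orthogonal to $\nu$ and $e$, and let $|t|\le1$. Put
$$A_j=\nu+\de(e+jte'),\qquad B_j=-\nu+\de(e+jte'),\qquad j=0,1,2.$$
These six points form a $\de$-bounded set, and they project into the two discs. So the polygon $(A_2,A_0,B_0,B_2)$ has a lift. Lemma \ref{median}, applied to $(A_0,B_0,B_2)$, lifts the segment $A_0B_1$. Applied next to $(B_1,A_0,A_2)$, it lifts the segment $B_1A_1$, with endpoints $s_-(B_1)$ and $s_+(A_1)$. Hence the meridian through $e+te'$ is liftable.

We have thus rotated a liftable meridian by any angle up to $\pi/4$, using Lemma \ref{median} twice. After four such steps all meridians are liftable. Their lifts define a lift of $S^2$, which coincides with $s_-$ near $-\nu$. Its image is open and compact. This is impossible, since $M$ is an open disc.
\end{proof}

\begin{definition}
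A \emph{string} in $M_r$ is a finite sequence $Z_0,\dots,Z_n$ of nonempty compact convex subsets of $\R^3$, together with lifts $s_i$ in $M_r$ of the sets $\conv(Z_{i-1}\cup Z_i)$, such that $s_i=s_{i+1}$ on $Z_i$.
\end{definition}

Several operations on strings leave $r$ unchanged. We may reverse a string, or concatenate two strings along a common lifted term. We may replace a term by a positive multiple of it, or by a compact convex subset of it. We may insert between $Z_{i-1}$ and $Z_i$ any compact convex subset of $\conv(Z_{i-1}\cup Z_i)$.

\begin{lemma}\label{sum}
For each $n$ and $\de$ there is $C=C(n,\de)$ with the following property. Let $Z_0,\dots,Z_l$, with $l\le n$, be a string in $M_r$ whose union is $\de$-bounded. Let $\de\le\la_i\le1/\de$, and assume that $r+C<R$. Then
$$Z_0,\quad\la_0Z_0+\dots+\la_lZ_l,\quad Z_l$$
is a string in $M_{r+C}$, with the same lifts on $Z_0$ and $Z_l$.
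\end{lemma}

\begin{proof}
Take $x\in Z_0$, $x'\in Z_l$ and $x_i\in Z_i$. The string provides a lift of the polygon $(x,\la_0x_0,\dots,\la_lx_l,x')$. Apply the merging rule $l$ times. All polygons which occur are $\de^2/(n+1)$-bounded. We obtain a lift of $(x,\sum\la_ix_i,x')$ with the same endpoints. Now apply Lemma \ref{convex} from $Z_0$ and from $Z_l$. The two lifts agree on the middle term, since both are given there by the lifted polygons.
\end{proof}

\begin{definition}
Let $a\ne b$ be points of $M$ with $N(a)=N(b)$. A \emph{good string} from $a$ to $b$ is a string of closed balls $B_0,\dots,B_n$, with centers $v_i$ and radii $w_i$, such that:
\begin{enumerate}
\item $|v_i|=1$, and the angle between $v_{i-1}$ and $v_i$ is at most $1/2$;
\item $B_0=B_n=\{N(a)\}$, and the lifts of $B_0$ and $B_n$ are $a$ and $b$;
\item $0<w_i\le1/10$ for $0<i<n$.
\end{enumerate}
Its \emph{weight} is $\Sigma=\sum_{0<i<n}1/w_i$.
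\end{definition}

Since $a\ne b$, a good string has $n\ge2$. Its weight is therefore at least $10$.

\begin{lemma}\label{halving}
There is an absolute constant $C_1$ with the following property. If $M_r$ contains a good string from $a$ to $b$ of weight $\Sigma$, and $r+C_1<R$, then $M_{r+C_1}$ contains a good string from $a$ to $b$ of weight at most $\Sigma/2$.
\end{lemma}

\begin{proof}
Fix the absolute constants
$$\theta=\frac1{112\cdot9^{20}},\qquad n_0=\frac{50}\theta,\qquad\eta=\frac\theta{150},\qquad\de=\frac{\eta^2}{100}.$$
We will apply Lemmas \ref{halfcircle} and \ref{sum} with parameters depending only on these constants, and a bounded number of times in succession. We let $C_1$ be the sum of the resulting constants.

\emph{Division into pieces.} Extend $v_i$ and $w_i$ to piecewise linear functions $v(t)$ and $w(t)$ on $[0,n]$. Then $\cos\frac14\le|v(t)|\le1$. The ball $B(t)$ with center $v(t)$ and radius $w(t)$ lies in the convex hull of the two neighboring balls, so it may be inserted in the string.

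Set $t_0=0$. Given $t_{k-1}<n$, let $t_k$ be the largest $t\le\min\{n,t_{k-1}+n_0\}$ such that $\conv v([t_{k-1},t])$ is at distance at least $\de$ from the origin. On an interval of length $2$ this distance is at least $\cos\frac14\cos\frac34>\de$. So the process stops at some $t_m=n$, and $t_k-t_{k-1}\ge2$ for $k<m$.

We call $[t_{k-1},t_k]$ the $k$-th piece. For $k<m$ we say that it is \emph{long} if its length is $n_0$, and \emph{saturated} otherwise. For a saturated piece the above distance is exactly $\de$. For $k<m$ put
$$I_k=\{i\in\mathbb Z\mid0<i<n,\ t_{k-1}-1<i<t_k+1\},\qquad\Sigma_k=\sum_{i\in I_k}\frac1{w_i}.$$
An index belongs to at most two of the sets $I_k$. Hence
\begin{equation}\label{overlap}
\sum_{k<m}\Sigma_k\le2\Sigma .
\end{equation}

Fix a piece. Let $\tau_0<\dots<\tau_l$ be its endpoints and the integers between them, so that $l\le n_0+1$. Let $e$ be the direction of the point of $\conv v([t_{k-1},t_k])$ nearest to the origin. Then $\ip{v(\tau_j)}e\ge\de$ for all $j$. The half-balls
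$$Z_j=\{v(\tau_j)+w(\tau_j)z\mid|z|\le1,\ \ip ze\ge0\},\qquad0\le j\le l,$$
form a string whose union is $\de$-bounded. A combination $\sum\la_jZ_j$ with positive coefficients is again such a half-ball. Its center is $f=\sum\la_jv(\tau_j)$ and its radius is $W=\sum\la_jw(\tau_j)$.

If $m=1$, Lemma \ref{sum} gives a polygon $(N(a),x,N(a))$ with a lift from $a$ to $b$. This polygon retraces itself, which forces $a=b$. Thus $m\ge2$.

For a saturated piece choose $\mu_j\ge0$ with $\sum\mu_j=1$ and $\sum\mu_jv(\tau_j)=\de e$. Put $\bar w=\sum\mu_jw(\tau_j)$.

\begin{claim}\label{thin}
For a saturated piece we have $1/(3\Sigma_k)\le\bar w\le\eta$.
\end{claim}

Expanding in the original vertices, we get $\de e=\sum\mu_i'v_i$ and $\bar w=\sum\mu_i'w_i$. These are convex combinations over $I_k\cup\{0,n\}$. Since $v_0=v_n$, the number $\mu=\mu_0'+\mu_n'$ satisfies $\mu\le\de+(1-\mu)$. Thus $1-\mu\ge1/3$, and
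$$\bar w\ge\tfrac13\min_{i\in I_k}w_i\ge\frac1{3\Sigma_k}.$$

Suppose now that $\bar w>\eta$. Choose $j$ with $\mu_j>0$ and $w(\tau_j)\ge\bar w$, and write $v=v(\tau_j)$. Since $\mu_j>0$, we have $\ip ve=\de$. Apply Lemma \ref{sum} to the string
$$Z_j,Z_{j-1},\dots,Z_0,Z_1,\dots,Z_l ,$$
which has at most $2n_0+3$ terms. Give each term the coefficient $\de/(2n_0+3)$, and add $\mu_i$ to the coefficient of one copy of each $Z_i$. The sum is a half-ball $F$ with center $f$ and radius $W$, where $|f|\le2\de$ and $W>\eta$. We obtain a lift of $\conv(Z_j\cup F)$ which agrees on $Z_j$ with the lift of the whole ball $B(\tau_j)$.

Put $x=v-\frac\eta2e$ and $x'=-\frac\eta2x$. Then $0.9\le|x|\le1.1$, and $B(\tau_j)$ contains the ball of radius $\eta/2$ about $x$. Moreover
$$\ip{x'-f}e\ge\frac\eta2\Bigl(\frac\eta2-\de\Bigr)-2\de\ge\frac{\eta^2}6,\qquad|x'-f|\le0.6\,\eta .$$
So $F$ contains the ball of radius $\eta^2/6$ about $x'$. The radial projections of these two balls contain the spherical discs of radius $\eta/4$ about $\pm x/|x|$.

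The polygon $(x,v,x')$ projects onto a half great circle joining these two points. Its first edge lies in $B(\tau_j)$ and its second edge lies in $\conv(Z_j\cup F)$. Hence it has a lift compatible with the lifts of the two discs. This contradicts Lemma \ref{halfcircle} and proves Claim \ref{thin}.

\begin{claim}\label{gain}
At bounded cost in $r$, the $k$-th piece can be replaced by a string $\{v(t_{k-1})\},F_k,\{v(t_k)\}$, with unchanged lifts at its ends. Here $F_k$ is a ball with unit center and radius $\omega_k\le1/10$, and $1/\omega_k\le\theta\,\Sigma_k$ for $k<m$.
\end{claim}

Apply Lemma \ref{sum} to $Z_0,\dots,Z_l$, and shrink the end terms to the points $v(t_{k-1})$ and $v(t_k)$. For the last piece take $\la_j=1$, and let $F_m$ be the single point $f/|f|$.

For $k<m$ the middle term contains the ball with center $f+We/2$ and radius $W/20$. Let $F_k$ be the positive multiple of this ball which has unit center. Since $W/2\le|f+We/2|\le|f|+W/2$, we get
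\begin{equation}\label{omega}
10\le\frac1{\omega_k}\le10+\frac{20|f|}W .
\end{equation}

For a long piece take $\la_j=1$, so that $|f|\le n_0+2$. The piece has at least $n_0-1$ integers in its interior. Hence $\Sigma_k\ge10(n_0-1)$, and the Cauchy--Schwarz inequality gives $W\ge(n_0-1)^2/\Sigma_k$. By (\ref{omega}),
$$\frac1{\omega_k}\le\Bigl(\frac1{n_0-1}+\frac{20(n_0+2)}{(n_0-1)^2}\Bigr)\Sigma_k\le\frac{50}{n_0}\,\Sigma_k=\theta\,\Sigma_k .$$

For a saturated piece take $\la_j=\mu_j+\de/(2n_0+3)$, so that $|f|\le2\de$ and $W\ge\bar w$. By (\ref{omega}) and Claim \ref{thin},
$$\frac1{\omega_k}\le\frac{10\eta+40\de}{\bar w}\le150\,\eta\,\Sigma_k=\theta\,\Sigma_k .$$
Claim \ref{gain} is established.

\emph{Restoring a good string.} Concatenate the strings of Claim \ref{gain}, and rescale the points $v(t_k)$ to unit length. Between any two consecutive centers insert six points which divide the spherical arc into seven equal parts. We obtain a string of balls $B_0,\dots,B_{14m}$ which satisfies conditions (1) and (2) of a good string. All radii are at most $1/10$, but most of them are zero.

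We spread the positive radii by \emph{passes}. In a pass we first treat all even indices $0<i<14m$ simultaneously, and then all odd ones. To treat $i$, replace $B_i$ by $B_{i-1}+B_i+B_{i+1}$, rescale this ball to have unit center, and reduce its radius to $1/10$ if it is larger. Lemma \ref{sum} permits this, since the union of three consecutive balls is $\frac12$-bounded.

Condition (1) is preserved. Indeed, $v_i$ and $v_{i-1}+v_{i+1}$ both lie in the convex cone of vectors at angle at most $1/2$ from $v_{i-1}$. So their sum lies in that cone, and the same holds for $v_{i+1}$.

The new radius is at least $\frac13\max\{w_{i-1},w_i,w_{i+1}\}$. So after one pass each interior radius is at least $\frac19$ of the largest previous radius at that index and its two neighbors.

Perform $20$ passes. For $k<m$, assign to $F_k$ the indices $14(k-1)<i\le14k$. Assign the remaining interior indices to $F_{m-1}$. Each $F_k$ receives at most $28$ indices, all within $20$ steps of its own position. At these indices the final radii are at least $9^{-20}\omega_k$. Thus the final string is good. By Claim \ref{gain} and (\ref{overlap}), its weight is at most
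$$28\cdot9^{20}\sum_{k<m}\frac1{\omega_k}\le56\cdot9^{20}\,\theta\,\Sigma=\frac\Sigma2 .\qedhere$$
\end{proof}

\begin{proof}[\bf Proof of Theorem A]
We may assume that $R>3$. Let $\ep>0$ be the minimum over $M_3$ of $\min\{1,|k_1|,|k_2|\}$, and let $U$ be the open ball of radius $5/2$ about $p$. On $M_3$ we have $\beta\ge\ep^2\alpha$. Let $x\in U$ and $\varrho\le\ep/2$. Lifting radial geodesics, we see that the spherical disc of radius $\varrho$ about $N(x)$ has a lift through $x$. The image of this lift is within distance $\varrho/\ep$ of $x$.

Let $d_\beta$ be the distance of $(U,\beta)$, and put
$$V=\{x\in U\mid d_\beta(p,x)\le60/\ep\}.$$
We claim that the $\beta$-area of $V$ exceeds $4\pi$. If $M_2\subset V$, this follows from (\ref{area}). Otherwise, since $M_2$ is connected, for each integer $0\le j\le60/\ep^2-1$ there is a point of $M_2$ at $d_\beta$-distance $j\ep$ from $p$. The lifted discs of radius $\ep/3$ through these points are pairwise disjoint and lie in $V$. There are at least $59/\ep^2$ of them, and each has $\beta$-area at least $\ep^2/4$. This proves the claim.

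Consequently $V$ contains points $a\ne b$ with $N(a)=N(b)$. They are joined in $U$ by a curve of $\beta$-length at most $121/\ep$. Divide this curve by points $a=x_0,\dots,x_n=b$ into arcs of $\beta$-length at most $\ep/20$, with $n\le2420/\ep^2+1$. Let $B_i$ be the ball with center $N(x_i)$ and radius $\ep/20$ for $0<i<n$, and let $B_0=B_n=\{N(a)\}$.

The set $\conv(B_i\cup B_{i+1})$ and the $N$-image of the arc from $x_i$ to $x_{i+1}$ both project into the disc of radius $\ep/2$ about $N(x_i)$. Hence the lifts of these discs make $B_0,\dots,B_n$ a good string in $M_3$. Its weight is at most $10^5\ep^{-3}$.

If $3+jC_1<R$, then $j$ applications of Lemma \ref{halving} give a good string of weight at most $2^{-j}10^5\ep^{-3}$. Every good string has weight at least $10$. Therefore
$$R\le3+C_1\bigl(1+\log_2(10^5\ep^{-3})\bigr).$$
This yields $\ep\le e^{-cR}$ for $R\ge R_0$, with absolute constants $c>0$ and $R_0$. So at some point $q\in M_3$ one principal curvature is at most $e^{-cR}$ in absolute value. Since $k_1k_2\le-1$, the other one has the opposite sign and absolute value at least $e^{cR}$. Thus $|H(q)|\ge\sinh(cR)$.
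\end{proof}

\begin{proof}[\bf Proof of Corollary B]
The first inequality follows from Theorem A, and the second is clear. For the third, consider the surface of revolution whose profile has arc length $s$ and is at distance $f(s)=\cosh s/(2\cosh R)$ from the axis. For $|s|\le R$ we have $f\le1/2$ and $|f'|\le1/2$, so the surface is defined on a neighborhood of this range. Its curvature is $-f''/f=-1$. The universal cover of the part $|s|\le R$ is the $R$-neighborhood of a geodesic in the hyperbolic plane, which contains a disc of radius $R$. There the principal curvatures have opposite signs, and their absolute values are
$$\frac{\sqrt{1-f'^2}}f\le2\cosh R\qquad\text{and}\qquad\frac f{\sqrt{1-f'^2}}\le1 .$$
Hence $|H|\le\cosh R$.
\end{proof}

\section{\bf Appendix - Proof of Lemma \ref{shortest}}

We may assume that $l\ne0$. Parametrize $\sigma$ by $y$-length, and note that it is injective. Put $g=l\circ y$. Banach's indicatrix theorem states that the variation of a continuous function on an interval is the integral over $t\in\R$ of the number of preimages of $t$. So it is enough to prove that, for almost every $t$, the curve $\gamma$ meets $\{g=t\}$ at least as many times as $\sigma$ does.

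Almost every $t$ has the following properties:
\begin{enumerate}
\item $t$ is a regular value of $g$ on each smooth arc of $\partial Q$, and $g\ne t$ at the corners of $Q$ and at the endpoints of $\sigma$;
\item $g\circ\sigma$ takes the value $t$ finitely many times, and $t$ is not a local extreme value of $g\circ\sigma$.
\end{enumerate}
Here (1) follows from Sard's theorem. Property (2) holds because $g\circ\sigma$ is Lipschitz, and a function on an interval has only countably many local extreme values.

Fix such a $t$. The set $Q\cap\{g=t\}$ is a compact one-dimensional manifold with boundary. The map $y$ sends each component of it locally injectively, hence injectively, into a straight line. So each component $\Gamma$ is an arc which meets $\partial Q$ exactly at its endpoints. It divides $Q$ into two parts, and near $\Gamma$ these parts are distinguished by the sign of $g-t$.

Suppose that $\sigma$ meets $\Gamma$ at two points $x$ and $x'$. The subarc of $\Gamma$ between them has $y$-length $|y(x)-y(x')|$. By minimality, $y$ maps the part of $\sigma$ between these points onto the segment from $y(x)$ to $y(x')$. Then $g\circ\sigma=t$ on an interval, contrary to (2).

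Thus $\sigma$ meets each component at most once. When it does, $g\circ\sigma-t$ changes sign, again by (2). So that component separates the endpoints of $\sigma$, and $\gamma$ must meet it too. This proves Lemma \ref{shortest}. \qed

\begin{thebibliography}{GMT}
\bibitem[Al]{al} Alexandrov, V., {\it Around Efimov's differential test for homeomorphism}, arXiv:2006.15322.
\bibitem[Ef]{ef} Efimov, N. V., {\it Generation of singularities on surfaces of negative curvature} (Russian), Mat. Sbornik {\bf 64} (1964), 286--320.
\bibitem[Fa]{fa} Falconer, K. J., {\it The geometry of fractal sets}, Cambridge University Press, 1985.
\bibitem[GMT]{gmt} G\'alvez, J. A., Mart\'\i nez, A., Teruel, J. L., {\it Complete surfaces with ends of non positive curvature}, arXiv:1405.0851.
\bibitem[GV]{gv} Gemmer, J. A., Venkataramani, S. C., {\it Shape selection in non-Euclidean plates}, arXiv:1005.4442.
\bibitem[HS]{hs} Hershberger, J., Snoeyink, J., {\it Computing minimum length paths of a given homotopy class}, Comput. Geom. {\bf 4} (1994), 63--97.
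\bibitem[Hi]{hi} Hilbert, D., {\it Ueber Fl\"achen von constanter Gaussscher Kr\"ummung}, Trans. Amer. Math. Soc. {\bf 2} (1901), 87--99.
\bibitem[Ku]{ku} Kuratowski, K., {\it Topology}, Vol. II, Academic Press, 1968.
\bibitem[Me]{me} Mendon\c ca, S., {\it Complete negatively curved immersed ends in $\R^3$}, arXiv:1405.1280.
\bibitem[Mi]{mi} Klotz Milnor, T., {\it Efimov's theorem about complete immersed surfaces of negative curvature}, Advances in Math. {\bf 8} (1972), 474--543.
\bibitem[SV]{sv} Shearman, T. L., Venkataramani, S. C., {\it Distributed branch points and the shape of elastic surfaces with constant negative curvature}, arXiv:2006.14461.
\end{thebibliography}

\end{document}
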